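\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Size of the well-rounded retract]{Size of the well-rounded retract for flat tori and Outer space}
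\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertices of the well-rounded retract for $\SL_n(\ZZ)$ are the perfect flat tori, or perfect lattices, of dimension $n$. We show that their number up to isometry lies between $n^{(3/4-o(1))n^2}$ and $n^{(5/4+o(1))n^2}$, and that at least $n^{(1/2-o(1))n^2}$ of them are local maxima of the systole. In particular, the logarithm of either count has order $n^2\log n$.

In Outer space, the corresponding complex consists of the graphs that are covered by their systoles, and its dimension is known to be too large in general. We prove that it collapses equivariantly onto a spine of the minimal dimension $2n-3$, which answers a question of Fortier Bourque.
\end{abstract}

\maketitle

\section{Introduction}

The shortest non-contractible closed curves in a flat torus, a metric graph or a hyperbolic surface are called its \emph{systoles}. The \emph{well-rounded retract} $\mathfrak W_n$ of Soul\'e \cite{Soule} and Ash \cite{Ash} consists of the marked flat $n$-tori of unit volume whose systoles span the rational first homology. It is a \emph{spine}, that is, an equivariant deformation retract, for the action of $\SL_n(\ZZ)$ on the space of all such tori. Its dimension is the virtual cohomological dimension (vcd) of $\SL_n(\ZZ)$, and Pettet and Souto \cite{PettetSouto} showed that it contains no smaller spine.

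Thurston \cite{Thurston} proposed to use systoles in the same way in Teichm\"uller space, and Fortier Bourque \cite{FB} studied the question in the Outer space $X_n$ of marked metric graphs of rank $n$. The latter proved that the homological definition fails to give a spine in either setting. He also proved that the set $V_n'\subset X_n$ of graphs that are covered by their systoles is a spine for $\Out(F_n)$, but that its dimension can be close to $3n$, whereas the vcd is $2n-3$ \cite{CullerVogtmann}.

The complexes $\mathfrak W_n$ and $V_n'$ have a common description. For tori and for graphs, the condition that no essential curve is shorter than $1$ is a system of linear inequalities on the metric, and the spine is the union of the bounded faces of the resulting polyhedra. In this paper we minimize convex functions on these polyhedra to find out how large the two spines are. For tori the dimension is known and the problem is to count the cells. For graphs the problem is to lower the dimension.

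An open cell of $\mathfrak W_n$ is the set of marked tori with a given collection of systoles. The vertices are the \emph{perfect} tori, those that are determined by the homotopy classes of their systoles. Among them are the \emph{extreme} tori, the local maxima of the systole length, which correspond to the locally densest lattice sphere packings. Let $p_n$ and $e_n$ be the numbers of perfect and of extreme tori of dimension $n$ up to isometry. Voronoi \cite{Voronoi} gave an algorithm that lists the perfect tori, which has been carried out up to dimension $9$. One has $p_7=33$ and $p_8=10916$, and $p_9$ exceeds two billion \cite{DSvW}. For large $n$, the best bounds that we are aware of are
\[
\exp\left(n^{1-\eps}\right)\leq p_n\leq \exp\left(O(n^2\log n)\right),
\]
due to Bacher \cite{Bacher} and van Woerden \cite{vW} respectively. Our main result is that the upper bound has the correct order.

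\begin{thm}\label{thm:perfect}
As $n\to\infty$, the number of perfect tori satisfies
\[
\tfrac34\, n^2\log n-\tfrac12\, n^2\log\log n-O(n^2)\;\leq\;\log p_n\;\leq\;\tfrac54\, n^2\log n+O(n^2).
\]
\end{thm}

We do not determine the leading constant. We expect it to be $3/4$, and the proof shows that this is the case unless almost all perfect tori are extremely degenerate (see Remark~\ref{rem:sharp}). At the other end of the complex we do obtain the leading constant, by a simpler argument that also applies to extreme tori. Let $t_n$ be the number of $\GL_n(\ZZ)$-orbits of top-dimensional cells in $\mathfrak W_n$.

\begin{thm}\label{thm:extreme}
As $n\to\infty$, we have
\[
\log t_n=\tfrac12\, n^2\log n+O(n^2)\quad\text{and}\quad \log e_n\geq \tfrac12\, n^2\log n-O(n^2).
\]
\end{thm}

Since $e_n\leq p_n$, both $\log e_n$ and $\log p_n$ are comparable to $n^2\log n$. Moreover, $\mathfrak W_n$ has far more orbits of vertices than of top-dimensional cells.

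The idea behind \thmref{thm:perfect} is that almost every torus is very close to a perfect one. A random lattice has polynomially many vectors of nearly minimal length, and these point in enough directions to obstruct every large deformation. The perfect tori must then be numerous for their small neighborhoods to cover most of the moduli space. Deforming an ellipsoid until it is blocked by the points of a random lattice is also the starting point of Klartag's sphere packing bound \cite{Klartag}. The upper bound in \thmref{thm:perfect} is van Woerden's volume argument, carried out in an exact fundamental domain.

We now turn to graphs. Fortier Bourque asked in \cite[Section 1]{FB} whether $V_n'$ contains a spine of dimension $2n-3$, and explained why pushing his retraction further by folding edges does not produce one. The answer is positive.

\begin{thm}\label{thm:outer}
For every $n\geq 2$, the set $V_n'$ collapses $\Out(F_n)$-equivariantly onto a simplicial complex of dimension $2n-3$. In particular, $X_n$ has a cocompact spine of minimal dimension in which every graph is covered by its systoles.
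\end{thm}

Irmer \cite{Irmer} has announced a statement of the same type for Thurston's set, which we neither use nor recover. Our proof relies on the convexity of the set of metrics with systole at least $1$ on a fixed graph, and does not apply to Teichm\"uller space.

\section{Flat tori}

We start by recalling four classical facts. Let $\calS$ be the space of real symmetric $n\times n$ matrices, of dimension $D=n(n+1)/2$, with the norm $\|A\|^2=\tr(A^2)$, and write $A[v]=v^\tp Av$. A lattice in $\RR^n$ is perfect if the matrices $vv^\tp$ span $\calS$ as $v$ ranges over its shortest non-zero vectors. We count lattices up to similarity. The volume $\omega_k$ of the unit ball in $\RR^k$ satisfies $\log\omega_k=-\frac k2\log k+O(k)$, and we let $\rho=\omega_n^{-1/n}$ be the radius of the ball of volume $1$ in $\RR^n$.

First, for a lattice $L$ and $m>0$, the set
\[
\calR(L,m)=\{Q\in\calS : Q[v]\geq m\text{ for all }v\in L\setminus\{0\}\}
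\]
is a locally finite polyhedron made of positive definite matrices. Its vertices are the matrices $Q$ such that $Q^{1/2}L$ is perfect with squared systole length $m$ (see \cite[Chapter 3]{Schurmann}).

Second, by Minkowski's convex body theorem, a lattice of covolume $1$ has a non-zero vector of length at most $\min(2\rho,\sqrt n)$.

Third, the measure $\vol=\prod_{i\leq j}dx_{ij}$ on $\calS$ is invariant under $x\mapsto gxg^\tp$ when $\det g=\pm1$, and is bounded above by the volume associated with the norm. Minkowski showed that a fundamental domain for $\GL_n(\ZZ)$ in the set of positive definite matrices of determinant at most $1$ has measure
\[
\upsilon_n=\frac{2}{n+1}\prod_{k=2}^n\pi^{-k/2}\,\Gamma(k/2)\,\zeta(k)
\]
(see \cite{Siegel36}). Stirling's formula then gives
\begin{equation}\label{eq:volume}
\log \upsilon_n=\tfrac14\, n^2\log n+O(n^2).
\end{equation}

Fourth, let $n\geq3$ and let $L$ be a random lattice of covolume $1$ for the Haar probability measure on $\SL_n(\RR)/\SL_n(\ZZ)$. Given a bounded Borel function $f$ on $\RR^n$ with compact support, put $\widehat f(L)=\sum_{v\in L\setminus\{0\}}f(v)$. The formulas of Siegel \cite{Siegel45} and Rogers \cite{Rogers55} state that
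\[
\EE\,\widehat f=\int f\qquad\text{and}\qquad \Var\widehat f=\sum_{(a,b)}\int f(ax)f(bx)\,dx,
\]
where the sum is over the pairs of coprime integers with $a>0$ and $b\neq0$. By the Cauchy--Schwarz inequality, each term is at most $|ab|^{-n/2}\int f^2$, so that
\begin{equation}\label{eq:variance}
\Var\widehat f\leq 2\,\zeta(3/2)^2\int f^2\leq 14\int f^2.
\end{equation}

The main step is to show that every traceless deformation of a random lattice shortens some nearly minimal vector by a definite amount. The estimate must hold for all deformations at once, and we achieve this by controlling a few moment tensors of the set of short vectors.

\begin{lem}\label{lem:random}
With probability $1-O(1/n)$, a random lattice $L\subset\RR^n$ of covolume $1$ has the following two properties.
\begin{enumerate}[\upshape(i)]
\item Every non-zero vector in $L$ has length at least $\rho\, n^{-1/n}$.
\item For every $A\in\calS$ with $\tr A=0$, there is a non-zero $v\in L$ such that
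\[
|v|\leq\rho\, n^{7/n}\quad\text{and}\quad A[v]\leq-\frac{\|A\|}{20n}\,|v|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The ball of radius $\rho\, n^{-1/n}$ has volume $1/n$, so (i) fails with probability at most $1/n$ by Siegel's formula.

The ball of radius $\rho\, n^{7/n}$ has volume $n^7$. Let $S$ be the set of non-zero vectors of $L$ in that ball, write $u_v=v/|v|$, and for $0\leq j\leq3$ define
\[
T_j=n^{-7}\sum_{v\in S}\left(u_vu_v^\tp\right)^{\otimes j}.
\]
By Siegel's formula, $\EE\, T_j=\int(uu^\tp)^{\otimes j}d\sigma(u)$, where $\sigma$ is the uniform probability measure on the unit sphere. Each tensor $(uu^\tp)^{\otimes j}$ has norm $1$. Applying \eqref{eq:variance} to every coordinate in an orthonormal basis and summing, we get $\EE\|T_j-\EE\, T_j\|^2\leq14\,n^{-7}$. By Chebyshev's inequality, with probability $1-O(1/n)$ we have
\begin{equation}\label{eq:tensors}
\|T_j-\EE\, T_j\|\leq\frac1{25\,n^3}\qquad\text{for }0\leq j\leq3.
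\end{equation}

We claim that \eqref{eq:tensors} implies (ii). We may assume that $\|A\|=1$. Let $Y(u)=nA[u]$. Since $Y(u)^j$ is the inner product of $n^jA^{\otimes j}$ with $(uu^\tp)^{\otimes j}$, we obtain
\begin{equation}\label{eq:moments}
\left|n^{-7}\sum_{v\in S}Y(u_v)^j-\int Y^j\,d\sigma\right|\leq\frac1{25}\qquad\text{for }0\leq j\leq3.
\end{equation}
If $z$ is a standard Gaussian vector, then the first three moments of $A[z]$ are $0$, $2\tr(A^2)$ and $8\tr(A^3)$. Dividing by the corresponding moments of $|z|^2$ gives
\[
\int Y\,d\sigma=0,\quad\int Y^2\,d\sigma=\frac{2n}{n+2}\geq1,\quad\int Y^3\,d\sigma=\frac{8n^2\tr(A^3)}{(n+2)(n+4)}\leq8.
\]
Now consider the polynomial
\[
\phi(y)=\left(y+\tfrac1{20}\right)(y-10)^2=y^3-19.95\,y^2+99\,y+5.
\]
We have $\int\phi(Y)\,d\sigma\leq8-19.95+5<-6$. The absolute values of the coefficients of $\phi$ add up to less than $125$, so \eqref{eq:moments} shows that $\sum_{v\in S}\phi(Y(u_v))$ is negative. Since $\phi(y)\geq0$ for $y\geq-1/20$, some $v\in S$ satisfies $Y(u_v)<-1/20$, as required.
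\end{proof}

It follows that such a lattice can be made perfect by a small deformation. To state this, we use the cylinder
\[
\calC=\{\lambda I+B : 0\leq\lambda\leq9,\ B\in\calS,\ \tr B=0,\ \|B\|\leq2880\log n\}.
\]
It is star-shaped about the origin and invariant under orthogonal conjugation. Its measure is at most $9\sqrt n\,\omega_{D-1}(2880\log n)^{D-1}$, so that
\begin{equation}\label{eq:cylinder}
\log\vol(\calC)\leq-\tfrac12\,n^2\log n+\tfrac12\,n^2\log\log n+O(n^2).
\end{equation}

\begin{lem}\label{lem:near}
If $L$ satisfies the conclusions of \lemref{lem:random}, then there is a positive definite $Q\in\calC$ of determinant $1$ such that $Q^{1/2}L$ is perfect.
\end{lem}

\begin{proof}
Let $m=\rho^2n^{-2/n}$. By (i), the identity belongs to $\calR(L,m)$. The trace is proper on this polyhedron, so it attains its minimum at a vertex $Q_0$, and $Q_0^{1/2}L$ is perfect. Write $Q_0=tI+A$ with $\tr A=0$. We have $0<t\leq1$ because $\tr Q_0\leq\tr I$. If $v$ is the vector given by (ii), then
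\[
1-\frac{\|A\|}{20n}\geq\frac{Q_0[v]}{|v|^2}\geq\frac{m}{\rho^2n^{14/n}}=n^{-16/n}\geq1-\frac{16\log n}{n},
\]
and hence $\|A\|\leq320\log n$.

Let $s=(\det Q_0)^{1/n}$. The convex body theorem applied to $Q_0^{1/2}L$ gives $m\leq4\rho^2s$, so that $s\geq n^{-2/n}/4\geq1/9$. Therefore $Q=Q_0/s$ lies in $\calC$.
\end{proof}

We can now count the perfect tori.

\begin{proof}[Proof of \thmref{thm:perfect}]
We begin with the lower bound. Let $P_1,\ldots,P_{p_n}$ be Gram matrices of determinant $1$ for the perfect lattices. To a lattice $L=g\ZZ^n$ of covolume $1$, associate the matrix $x=(g^\tp g)^{-1}$, which is well defined modulo $\GL_n(\ZZ)$. By the uniqueness of invariant measures, the probability that $x$ lies in the orbit of a Borel set $\Omega$ of positive definite matrices of determinant $1$ is at most
\[
\vol\{ty : y\in\Omega,\ 0<t\leq1\}/\upsilon_n.
\]

If $n$ is large, then with probability at least $1/2$ there is a matrix $Q$ as in \lemref{lem:near}. We can then choose the basis $g$ of $L$ so that $g^\tp Qg=P_k$ for some $k$. The symmetric matrix $P_k^{1/2}xP_k^{1/2}$ has the same eigenvalues as $xP_k=g^{-1}Qg$. It is therefore orthogonally conjugate to $Q$ and belongs to $\calC$. In other words, $x$ lies in the set $P_k^{-1/2}\,\calC\,P_k^{-1/2}$, which is star-shaped and has the same measure as $\calC$. Summing over $k$ gives
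\[
\frac12\leq\frac{p_n\vol(\calC)}{\upsilon_n},
\]
and the lower bound follows from \eqref{eq:volume} and \eqref{eq:cylinder}.

For the upper bound, let $Q$ be a vertex of $\calR(\ZZ^n,1)$ and let $\Pi_Q$ be the convex hull of $0$ and the matrices $vv^\tp$ with $v\in\ZZ^n$ and $Q[v]=1$. This is a $D$-dimensional polytope with integer vertices, so $\vol(\Pi_Q)\geq1/D!$. The convex body theorem shows that $\gamma=(\det Q)^{-1/n}$ is at most $n$. Hence
\begin{equation}\label{eq:delta}
\delta(Q):=D!\,\gamma^{-D}\vol(\Pi_Q)\geq n^{-D}.
\end{equation}

Every $x\in\Pi_Q$ is positive semi-definite with $\tr(Qx)\leq1$, so $\det x\leq(\gamma/n)^n$ by the inequality of arithmetic and geometric means. The dilated polytope $(n/\gamma)\Pi_Q$ thus lies in the region where $\det\leq1$, and its measure is $n^D\delta(Q)/D!$. These polytopes have disjoint interiors. Indeed, if $x$ is interior to the cone over $\Pi_Q$, then $x$ is a positive combination of all the $vv^\tp$ above, so $Q$ is the only point where $Q'\mapsto\tr(Q'x)$ attains its minimum on $\calR(\ZZ^n,1)$. Lastly, the stabilizer of $Q$ in $\GL_n(\ZZ)$ is finite, so it injects into $\GL_n(\ZZ/3\ZZ)$ and has order at most $3^{n^2}$. Summing over one vertex from each orbit, we obtain
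\begin{equation}\label{eq:mass}
\sum_Q\delta(Q)\leq3^{n^2}D!\,n^{-D}\upsilon_n=\exp\left(\tfrac34\,n^2\log n+O(n^2)\right).
\end{equation}
The upper bound follows from \eqref{eq:delta} and \eqref{eq:mass}.
\end{proof}

\begin{remark}\label{rem:sharp}
The number $\delta(Q)$ is $D!$ times the measure of the convex hull of $0$ and the matrices $uu^\tp$, where $u$ ranges over the unit vectors in the directions of the systoles. It is small when these matrices come close to not spanning $\calS$. By \eqref{eq:mass}, at most $n^{(3/4+\eps+o(1))n^2}$ perfect tori have $\delta\geq n^{-\eps n^2}$. The exponent $3/4$ in \thmref{thm:perfect} is therefore sharp unless, for some $\eps>0$ and along a sequence of dimensions, almost all perfect tori have $\delta<n^{-\eps n^2}$.
\end{remark}

For the second theorem, we enlarge a fixed lattice without creating any short vectors. This is the averaging argument from Rogers' proof of the Minkowski--Hlawka theorem \cite{Rogers47}. Recall that the root lattice $\mathsf D_n$ consists of the vectors in $\ZZ^n$ whose coordinates have an even sum.

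\begin{lem}\label{lem:over}
Let $L_0$ be $\ZZ^n$ or $\mathsf D_n$. For large $n$, at least $\exp\left(\frac12n^2\log n-O(n^2)\right)$ lattices $L\supset L_0$ have the same shortest non-zero vectors as $L_0$.
\end{lem}

\begin{proof}
By Bertrand's postulate, there is a prime $q$ between $2^{-n-2}/\omega_n$ and $2^{-n-1}/\omega_n$. It satisfies $\log q=\frac n2\log n+O(n)$. The lattices that contain $L_0$ with index $q$ correspond to the lines in $\frac1qL_0/L_0$, so there are at least $q^{n-1}$ of them, and each vector in $\frac1qL_0\setminus L_0$ belongs to exactly one. The number of vectors of length at most $\sqrt2$ in $\frac1q\ZZ^n$ is at most
\[
\omega_n\left(\sqrt2\,q+\sqrt n/2\right)^n\leq\omega_n(2q)^n\leq q^{n-1}/2.
\]
Thus at least $q^{n-1}/2$ of these lattices have no vector of length at most $\sqrt2$ outside of $L_0$.
\end{proof}

\begin{proof}[Proof of \thmref{thm:extreme}]
By Voronoi's criterion, a lattice is extreme if and only if it is perfect and eutactic, and both conditions depend only on its set of shortest vectors. The lattice $\mathsf D_n$ is extreme for $n\geq3$ (see \cite[Chapters 3 and 4]{Martinet}), hence so are all the lattices obtained from it in \lemref{lem:over}. A similarity between two of them permutes the roots of $\mathsf D_n$, so it is one of the $2^nn!$ signed permutations if $n\geq5$. This proves the bound on $e_n$.

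The top-dimensional cells of $\mathfrak W_n$ are those with exactly $n$ pairs $\pm v_i$ of shortest vectors, since any further pair imposes an independent linear condition on the quadratic form. Taking the $v_i$ as coordinates identifies the lattice with some $L\supset\ZZ^n$. Two cells are in the same orbit if and only if the resulting lattices differ by a signed permutation. \lemref{lem:over} with $L_0=\ZZ^n$ now gives the lower bound on $t_n$.

Conversely, if $|v_i|=1$, then the $v_i$ span a lattice of covolume at most $1$, while the whole lattice has covolume at least $n^{-n/2}$ by the convex body theorem. Hence $[L:\ZZ^n]\leq n^{n/2}$. By duality, the number of lattices containing $\ZZ^n$ with index $k$ is the number $a_n(k)$ of subgroups of index $k$ in $\ZZ^n$. The recursion $a_n(k)=\sum_{d\mid k}d^{n-1}a_{n-1}(k/d)$ shows that $a_n(k)\leq k^n$, and we conclude that $t_n\leq n^{n(n+1)/2}$.
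\end{proof}

\section{Outer space}

It remains to prove \thmref{thm:outer}. We first describe $V_n'$ as a polyhedral complex. We normalize metric graphs by their systole rather than their volume. For a marked graph $\Gamma$ of rank $n$ with edge set $E$ and all vertices of degree at least $3$, let
\[
P_\Gamma=\left\{\ell\in\RR_{\geq0}^E : \ell(\gamma)\geq1\text{ for every embedded cycle }\gamma\right\}.
\]
The edges of length zero for $\ell\in P_\Gamma$ form a forest, and the face of $P_\Gamma$ on which a forest $\Phi$ has length zero is $P_{\Gamma/\Phi}$. The smallest face containing $\ell$ is bounded if and only if every edge either has length zero or lies in a cycle of length $1$. The bounded faces of the polyhedra $P_\Gamma$ are therefore the cells of a locally finite polyhedral structure on $V_n'$, with finitely many orbits under $\Out(F_n)$. The simplices of its barycentric subdivision are the non-empty \emph{chains} of cells, that is, the sets of cells that are totally ordered by inclusion.

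We will use discrete Morse theory \cite{Forman,Freij} in the following form. A \emph{ranking} of a set of chains is a function from it to a finite totally ordered set such that
\begin{itemize}
\item if $\sigma\subset\tau$, then the rank of $\sigma$ is at most that of $\tau$;
\item each chain contains or is contained in at most one other chain of the same rank, called its \emph{partner}, and the two differ by one member.
\end{itemize}
A chain without a partner is \emph{critical}. Our goal is an invariant ranking with no critical simplex of dimension above $2n-3$.

For a simple polyhedron without symmetries, one could use a generic linear function. The polyhedra $P_\Gamma$ are neither simple nor asymmetric in general, so we use a strictly convex function and induction on links, following an idea of Adiprasito and Benedetti \cite{AB1,AB2}. The statement that survives the induction is the following.

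Let $I$ be a finite set, let $J\subseteq I$, let $\calA\subseteq\RR^I$ be an affine subspace (possibly empty), and let $P=\calA\cap\RR_{\geq0}^I$. For a point or a non-empty face $F$ of $P$, denote by $Z(F)\subseteq I$ the set of coordinates that vanish on $F$. Let
\[
r=\max_{x\in P}|J\cap Z(x)|,
\]
with $r=-1$ if $P$ is empty. A chain of faces is \emph{interior} if no coordinate in $J$ vanishes on all of its members. The empty chain is allowed, and it is interior exactly when $J=\varnothing$.

\begin{lem}\label{lem:ranking}
Let $\calK$ be a set of non-empty faces of $P$ that contains the bounded ones and is closed under taking non-empty faces. Let $H$ be a finite group acting on $I$ and preserving $\calA$, $J$ and $\calK$. Then the interior chains in $\calK$ admit an $H$-invariant ranking in which every critical chain has at most $r+1$ members. If $r=|J|$, then there is such a ranking with no critical chain.
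\end{lem}

\begin{proof}
We argue by induction on the dimension of $\calA$. There is nothing to prove if $P$ is empty. Otherwise, consider the function
\[
f(x)=\sum_{i\in I}(x_i+1)^2+M\sum_{j\in J}x_j
\]
with $M\geq0$. It is invariant, proper and strictly convex, and its partial derivatives are positive on $P$. Let $p_0$ be the point where it attains its minimum on $P$.

If $r=|J|$, we choose $M$ so that $J\subseteq Z(p_0)$. To see that this is possible, let $p$ minimize $f$ on the non-empty face where all the coordinates in $J$ vanish. This point does not depend on $M$. The tangent cone of $P$ at $p$ is generated by finitely many vectors $u$. Each of them is either tangent to that face, in which case $df_p(u)\geq0$, or has $\sum_{j\in J}u_j>0$, in which case $df_p(u)\geq0$ once $M$ is large. For such $M$ we have $p=p_0$.

For $F\in\calK$, let $p_F$ be the point where $f$ attains its minimum on $F$, and let $F^*\subseteq F$ be the face that contains $p_F$ in its relative interior. Define the \emph{height} of $F$ to be the pair $(f(p_F),\dim F)$, ordered lexicographically. The members of a chain have distinct heights, so every non-empty chain has a unique \emph{highest} member. We will rank the interior chains with a given highest member separately, by integers. The rank of a chain is then the pair formed by the height of its highest member and this integer, again ordered lexicographically. This yields a ranking, because nested chains whose highest members have equal heights have the same highest member.

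Suppose first that the highest member $F$ of $\sigma$ satisfies $F^*\neq F$. A member $F'\subset F$ of $\sigma$ has $f(p_{F'})\leq f(p_F)$, so it contains $p_F$ and hence $F^*$. Thus $F^*$ is contained in every member of $\sigma$, and it is lower than $F$. Adding or removing $F^*$ changes neither the highest nor the largest member, so it preserves the property of being interior. We give $\sigma$ the integer $|\sigma\cup\{F^*\}|$, and none of these chains is critical.

Suppose now that the highest member $G$ satisfies $G^*=G$, and write $p=p_G$. The proper faces of $G$ are higher than $G$. The other members of the chain are therefore faces $F\supset G$ with $f(p_F)<f(p)$, which means that $df_p$ takes a negative value on the tangent cone of $F$ at $p$. We call such faces of $P$ \emph{descending}.

Let $I'=Z(G)$ and $J'=J\cap I'$, let $\pi:\RR^I\to\RR^{I'}$ be the projection, and let $U$ be the vector space parallel to $\calA$. The kernel of $\pi$ in $U$ is the tangent space of $G$, on which $df_p$ vanishes. Set
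\[
\calA'=\pi\{u\in U : df_p(u)=-1\}\quad\text{and}\quad P'=\calA'\cap\RR_{\geq0}^{I'}.
\]
The space $\calA'$ is empty or of smaller dimension than $\calA$. If $u\in U$ and $\pi(u)\geq0$, then for small $\eps>0$ the point $p+\eps u$ lies in $P$ and has the same vanishing coordinates as $\pi(u)$. Moreover, a descending face has a tangent vector with $df_p<0$ that points into its relative interior. It follows that there is an order-preserving bijection $F\mapsto F'$ from the descending faces to the non-empty faces of $P'$, with $Z(F')=Z(F)$.

Let $\calK'$ be the set of faces $F'$ with $F\in\calK$. It is closed under taking non-empty faces, and we claim that it contains the bounded faces of $P'$. Indeed, if $F$ is unbounded, then it has a non-zero recession vector $w\geq0$, and $df_p(w)>0$. Pick $u\in U$ with $df_p(u)=-1$ and $\pi(u)\in F'$, and note that $\pi(u)\neq0$. The vector $w+df_p(w)\,u$ is annihilated by $df_p$, and its projection is non-negative, non-zero, and vanishes on $Z(F)$. Hence $F'$ is unbounded, which proves the claim.

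Removing $G$ identifies the interior chains with highest member $G$ with the chains in $\calK'$ that are interior with respect to $J'$. We rank these by the induction hypothesis, applied to the stabilizer of $G$ in $H$, and transport the result to the orbit of $G$. Let $r'$ be the value of $r$ for $(P',J')$. Critical chains only occur if $r'<|J'|$, and with $G$ put back they have at most
\[
r'+2\leq|J'|+1\leq r+1
\]
members. This proves the first assertion if $r<|J|$, as the empty chain is not interior in that case.

Lastly, suppose that $r=|J|$. If $p\neq p_0$, then $df_p(p_0-p)<0$ and $p_0-p$ vanishes on $J'$. A positive multiple of $\pi(p_0-p)$ thus lies in $P'$ and shows that $r'=|J'|$, so there is no critical chain with highest member $G$. The only remaining face is the face $G_0$ that contains $p_0$ in its relative interior. It is bounded because $df_{p_0}$ vanishes on its tangent space, so it belongs to $\calK$. It is lower than every other face, so the only chain with highest member $G_0$ is $\{G_0\}$. Since $J\subseteq Z(G_0)$, this chain is interior exactly when $J=\varnothing$, that is, exactly when the empty chain is. In that case we give the empty chain the same rank as $\{G_0\}$, and no critical chain is left.
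\end{proof}

\begin{proof}[Proof of \thmref{thm:outer}]
Let $\Gamma$ be a marked graph. The edge lengths $\ell(e)$ and the quantities $\ell(\gamma)-1$, for $\gamma$ an embedded cycle, are coordinates that put $P_\Gamma$ in the form $\calA\cap\RR_{\geq0}^I$. We apply \lemref{lem:ranking} with $J=E$, with $\calK$ the set of bounded faces, and with $H$ the finite stabilizer of $\Gamma$ in $\Out(F_n)$. The graph $\Gamma$ has at most $2n-2$ vertices, so a forest in it has at most $2n-3$ edges and $r\leq2n-3$. The critical chains are therefore simplices of dimension at most $2n-3$.

We do this for one marked graph in each orbit and extend by the group action. Every simplex $\sigma$ in the barycentric subdivision of $V_n'$ is an interior chain for exactly one marked graph $\Gamma_\sigma$, namely, the graph underlying the points in the relative interior of its largest cell. If $\sigma\subset\tau$, then $\Gamma_\sigma$ either equals $\Gamma_\tau$ or has fewer edges. Ordering the simplices first by the number of edges of $\Gamma_\sigma$ and then by the above rankings gives an $\Out(F_n)$-invariant ranking of all the simplices. In this ranking, every simplex of dimension at least $2n-2$ has a partner.

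We now go through the finitely many ranks in decreasing order. At each step, we remove all the pairs of partners $\sigma\subset\tau$ of the current rank with $\dim\tau\geq2n-2$. Any simplex other than $\tau$ that strictly contains such a $\sigma$ has a larger rank and dimension at least $2n-2$, so it has already been removed. In other words, $\sigma$ is a free face of $\tau$, and the removal is an elementary collapse. The collapses at a given step involve disjoint pairs of simplices and are permuted by $\Out(F_n)$, so together they define an equivariant deformation retraction.

The process ends with an invariant cocompact subcomplex $R_n\subseteq V_n'$ of dimension at most $2n-3$. Since $V_n'$ is an equivariant deformation retract of $X_n$ by \cite[Theorem 1.3]{FB}, so is $R_n$. Its dimension cannot be smaller than the vcd of $\Out(F_n)$, and is therefore equal to $2n-3$.
\end{proof}

\end{document}
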